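# Stability Near Colliding Components With Applications to Robust Estimation of Gaussian Mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the distribution of a Gaussian mixture identifies its components. If two mixtures of at most $k$ Gaussians are within $\eta$ in total variation, their components can be coupled so that the mean total variation distance between coupled components is at most $C_k\eta^{1/(4k-2)}$. The constant depends on $k$ only. There is no restriction on the dimension, means, covariance matrices, weights, or separation, and the exponent is optimal for every $k\ge2$. Bounds of this generality were previously known only with an unspecified exponent. It follows that, when a fraction $\eta$ of a large sample consists of outliers, the minimax error for the components has exact order $\eta^{1/(4k-2)}$. We also obtain a closed-form expression for the total variation distance between two arbitrary Gaussian mixtures, accurate up to a factor depending on $k$ only. The proofs rest on showing that standardized linear combinations of the component densities have non-zero limits at points of singular information.

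## 1 Introduction

In applications of Gaussian mixtures the components are usually of primary interest, while the data inform directly only about their weighted sum. Inference therefore requires stability: mixtures that are close as distributions should have components that are close. A sharp form of stability is particularly important when a fraction $\eta$ of the observations are outliers, since no sample size then determines the distribution to better than order $\eta$. The difficulty is that the Fisher information is singular wherever components coincide. We call such configurations critical. Several components can approach one another at different speeds, the dimension can be large, and the covariance matrices can be arbitrarily ill-conditioned. We give a stability bound that (i) has the best possible exponent, (ii) has a constant depending only on the number of components, and (iii) holds on the whole parameter set.

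To state the bound, let $V(p,p')=\|p-p'\|_1/2$ be the total variation distance. Let $\mathcal G_{k,d}$ be the set of probability measures $G$ with at most $k$ atoms on the set of non-degenerate Gaussian densities on $\mathbb R^d$, and let $p_G=\int p\,G(\mathrm dp)$ be the mixture density. We compare components using the affine-invariant distance
$$
W_q(G,G')=\inf_\pi\Big\{\int V(p,p')^q\,\pi(\mathrm dp,\mathrm dp')\Big\}^{1/q},
$$
where $\pi$ ranges over couplings of $G$ and $G'$. We show there are $c_k,C_k\in(0,\infty)$ such that, for all $k\ge2$, $d\ge1$, $\eta\in(0,1]$, and $1\le q\le4k-2$,
$$
c_k\eta^{1/(4k-2)}\le\sup\{W_q(G,G'):G,G'\in\mathcal G_{k,d},\ V(p_G,p_{G'})\le\eta\}\le C_k\eta^{1/(4k-2)}.\tag{1}
$$

Polynomial stability goes back to Kalai et al. (2010) and Moitra and Valiant (2010), whose bounds depend on the dimension. Removing that dependence was a central step in the robust learning of Gaussian mixtures (Kane, 2021; Liu and Moitra, 2021; Bakshi et al., 2022). The result closest to (1) is that of Bakshi et al. (2022), which covers arbitrary mixtures with a small, unspecified exponent depending on $k$. Sharp exponents are known for special classes. These include one-parameter families on compact sets (Heinrich and Kahn, 2018), Gaussian mixtures with bounded means and a common covariance matrix (Wu and Yang, 2020; Doss et al., 2023; Bui, 2026), and two univariate components (Hardt and Price, 2015; Manole and Ho, 2020). For unequal covariance matrices there are also pointwise bounds, with constants depending on one of the mixtures (Ho and Nguyen, 2016); their exponent was recently found by Zhang and Zhang (2026). To our knowledge, the exponent in (1) has not been determined for any $k\geq2$ with a constant free of the dimension and the parameters.

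Our approach comes from Ekvall and Bottai (2022), who studied confidence regions near singular information. They rescale a vanishing score so that it converges to a combination of higher-order derivatives, note that standardization cancels the rescaling, and obtain uniform statements from limits along arbitrary sequences. We apply these steps to linear combinations of component densities, which are the scores for the mixture weights up to a common factor. Their assumption that the limit is non-degenerate is replaced by a proof, based on a count of sign changes due to Kalai et al. (2010). To remove the dimension we use localization (Lovász and Simonovits, 1993; Fradelizi and Guédon, 2006), as Carbery and Wright (2001) did for polynomials.

Section 2 develops the theory for a class of log-concave densities. Section 3 proves (1) and gives applications, and Section 4 concludes. First, an example shows both the cancellation at a critical point and the role of the dimension.

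**Example 1.** Let $\phi$ be the standard normal density and
$$
f_\theta=\tfrac12\mathcal N(\theta,1)+\tfrac12\mathcal N(-\theta,1)-\mathcal N(0,1+\theta^2),
$$
identifying distributions with their densities. The three components are at mutual distances of order $\theta$ as $\theta\downarrow0$. The Fourier transform of $f_\theta$ is $\{\cos(\theta\xi)-e^{-\theta^2\xi^2/2}\}e^{-\xi^2/2}$, so the first three derivatives in $\theta$ vanish at zero and $f_\theta/\theta^4\to-\phi^{(4)}/12$ in $L^1$. Thus $f_\theta$ degenerates, while $f_\theta/\|f_\theta\|_1$ has a non-zero limit.

Projections do not reduce the general problem to one dimension. For $0<\theta\le1$, the distance between $\mathcal N(0,I_d)$ and $\mathcal N\{0,(1+\theta/\sqrt d)I_d\}$ is of order $\theta$, but every one-dimensional projection gives a distance of order $\theta/\sqrt d$.

## 2 Linear combinations near critical points

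### 2.1 Definitions and assumptions

Fix $N\ge2$ and $s\in\{1,2\}$, and put
$$
r=s(N-1).
$$

**Definition 1.** Probability densities $p_1,\dots,p_N$ on $\mathbb R^d$ form a *family of degree $s$* if each is log-concave and $p_i=p_1e^{P_i}$ for real polynomials $P_i$ of degree at most $s$.

Any non-degenerate Gaussian densities form a family of degree two, as do their normalized restrictions to a common convex body. Members of a natural exponential family with log-concave carrier form a family of degree one. For $c\in\mathbb R^N$ and $A\subseteq\{1,\dots,N\}$, write
$$
f_A=\sum_{i\in A}c_ip_i,\qquad f=\sum_{i=1}^Nc_ip_i.
$$

**Definition 2.** Given distances between at most $N$ indices, a set $A$ is *$h$-separated* if every $i\in A$ is at distance at least $h$ from every $j\notin A$. The *$h$-clusters* are the connected components of the graph joining indices at distance less than $h$.

Each $h$-cluster is $h$-separated and has diameter less than $Nh$. In particular, a set of diameter $\delta>0$ has at least two $(\delta/N)$-clusters. The main result of the section follows.

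**Theorem 2.1.** *There are $C_N<\infty$ and $\tau_N>0$, depending on $N$ only, such that the following hold for every $d$, every family of degree $s$ on $\mathbb R^d$, and every $c\in\mathbb R^N$.*

*(i) If $0<h\le1$ and $A$ is $h$-separated for the distances $V(p_i,p_j)$, then $\|f_A\|_1\le C_Nh^{-r}\|f\|_1$.*

*(ii) If $V(p_1,p_i)\le\tau_N$ and $p_i^2/p_1$ is log-concave for every $i$, then $\int f^2/p_1\le C_N\|f\|_1^2$.*

Part (i) limits the cancellation between separated groups. Example 1 shows its exponent is attained when $N=3$ and $s=2$. To interpret (ii), note that $\int f^2/p_1=c^{\mathsf T}\mathcal Ic$, where $\mathcal I_{ij}=\int p_ip_j/p_1$ is the second moment matrix of the scores $p_i/p_1$ for the weights. This matrix is singular at critical points. Part (ii) says that $f$, standardized by $\mathcal I$, nevertheless stays away from zero in $L^1$. Smaller families are covered by repeating a density with coefficient zero.

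### 2.2 Limits of standardized sums

In this subsection the dimension $m\ge1$ is fixed. Constants $C$ may change between occurrences and may depend on $m$, $N$, and the bounds $L$ and $\gamma$ below. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm, and $B$ for the open unit ball of $\mathbb R^m$.

Let $\mathcal Q$ be the set of real polynomials $Q(x)=b^{\mathsf T}x+x^{\mathsf T}Sx$ with $S$ symmetric, where $S=0$ if $s=1$. Define
$$
\rho(Q)=\max(|b|,\|S\|^{1/2}).
$$
Then $\rho$ is subadditive, $\rho\{Q(\delta\,\cdot)\}=\delta\rho(Q)$ for $\delta>0$, and $|Q(z)|\le\rho(Q)|z|+\rho(Q)^2|z|^2$ on $\mathbb C^m$.

A *sum* is an expression $F=\sum_{i\in I}c_ie^{Q_i}$ with $|I|\le N$, $c_i\in\mathbb R$, and $Q_i\in\mathcal Q$. We write $F_A$ for its part indexed by $A$. It is *$L$-bounded* if $\rho(Q_i)\le L$ for all $i$. Separation and diameter refer here to the distances $\rho(Q_i-Q_j)$.

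For an entire function $F$, let $\mathsf TF$ be its Taylor polynomial of degree $r$ at zero, and let $M(F)$ be the largest absolute coefficient of $\mathsf TF$. For $\rho(Q)\le L$ and $\delta>0$,
$$
M(Fe^Q)\le CM(F),\qquad M\{F(\delta\,\cdot)\}\le\max(1,\delta)^rM(F).\tag{2}
$$
Using $-Q$ and $1/\delta$ gives the reverse inequalities. The next result says that $M(F)$ is the right standardization, regardless of how the exponents collide.

**Proposition 2.2.** *Every $L$-bounded sum satisfies*

*(i) $|F(z)|\le CM(F)e^{C|z|^2}$ for all $z\in\mathbb C^m$;*

*(ii) $M(F_A)\le CM(F)$ if $A$ is $\gamma$-separated, $\gamma>0$.*

The proof uses a lemma showing that limits of sums cannot vanish to high order.

**Lemma 2.3.** *Suppose $L$-bounded sums $F_n$ satisfy $|F_n(z)|\le Ke^{K|z|^2}$ and converge locally uniformly on $\mathbb C^m$ to $F\not\equiv0$. Then $M(F)>0$.*

*Proof.* Restricting to a real line through zero on which $F\not\equiv0$, we may take $m=1$. Write $F_n(y)=\sum_ic_{ni}\exp(\mu_{ni}y+t_{ni}y^2/2)$ and fix $v>2K+2L^2$. The function
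$$
g_n=\sum_ic_{ni}\,\mathcal N(\mu_{ni},t_{ni}+v)
$$
has Fourier transform $F_n(\mathrm i\xi)e^{-v\xi^2/2}$. By dominated convergence, $g_n$ tends pointwise to the function $g\not\equiv0$ with Fourier transform $F(\mathrm i\xi)e^{-v\xi^2/2}$. Cauchy's estimates show that this transform, and hence $g$, is a Schwartz function.

Each $g_n$ has at most $r$ sign changes. For $s=1$ the variances are equal, and this is Descartes' rule for exponential sums. For $s=2$, Kalai et al. (2010) proved that a non-trivial linear combination of $N$ univariate Gaussian densities with distinct variances has at most $2(N-1)$ zeros. Equal variances are covered by perturbation, because sign changes persist under small perturbations.

The limit $g$ therefore also has at most $r$ sign changes, so there is a non-zero polynomial $P$ of degree at most $r$ with $Pg\ge0$. Then $\int Pg>0$, and some moment of $g$ of order at most $r$ is non-zero. Equivalently, $F(\mathrm i\xi)e^{-v\xi^2/2}$ has a non-zero derivative of order at most $r$ at zero. Thus $M(F)>0$. ∎

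*Proof of Proposition 2.2.* We use induction on the number of terms, for all $L$ and $\gamma$ simultaneously. Both claims are clear for one term.

We first record a rescaling estimate. Let $F$ be $L$-bounded with diameter $\delta\in(0,1]$. Pick $j\in I$ and set $E=Fe^{-Q_j}$ and $H=E(\cdot/\delta)$. Then $H$ is a $1$-bounded sum of diameter one, and $M(H)\le\delta^{-r}M(E)$. Suppose (i) holds for $H$. Since $H-\mathsf TH$ vanishes to order $r+1$, Schwarz's lemma inside the unit ball and (i) outside it give
$$
|H(w)-\mathsf TH(w)|\le CM(H)|w|^{r+1}e^{C|w|^2}.
$$
Taking $w=\delta z$ yields
$$
|E(z)-\mathsf TE(z)|\le C\delta M(E)e^{C|z|^2}.\tag{3}
$$
This also holds if $\delta=0$, when $E$ is constant. By (2), the bound (3) implies (i) for $F$.

Now fix the number of terms and assume (i) for all sums with fewer terms. Suppose (ii) fails, so that $M(F)=o\{M(F_A)\}$ along a sequence of sums with $M(F_A)>0$; we suppress the sequence index. Passing to a subsequence, $A$ is a fixed non-empty proper subset and each $Q_i$ converges. Group the indices by their limits. This gives groups $I_1,\dots,I_g$ with distinct limits $Q^1,\dots,Q^g$, where $g\ge2$ and $A$ is a union of groups. Scale the coefficients so that $\sum_aM(F_{I_a})=1$. Then $M(F)\to0$.

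Each group has fewer terms than $F$ and diameter tending to zero, so (3) applies to it. Along a further subsequence, therefore, $F_{I_a}\to P_ae^{Q^a}$ locally uniformly, for polynomials $P_a$, with a common bound $Ce^{C|z|^2}$. The normalization ensures that some $P_a$ is non-zero. The limit $\sum_aP_ae^{Q^a}$ of $F$ is then not identically zero, because one term dominates the others at infinity along a generic ray. Lemma 2.3 now contradicts $M(F)\to0$, which proves (ii).

If $F$ has diameter at least one, it has at least two $(1/N)$-clusters. Applying (ii) and the induction hypothesis to each cluster proves (i) for $F$. Sums of smaller diameter are then covered by (3). ∎

We next make the dependence on the separation explicit and improve the growth bound at real arguments.

**Corollary 2.4.** *Every $L$-bounded sum satisfies*

*(i) $M(F_A)\le Ch^{-r}M(F)$ if $A$ is $h$-separated, $0<h\le1$;*

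*(ii) $|F(x)|\le CM(F)(1+|x|)^{2r}\sum_{i\in I}e^{Q_i(x)}$ for all $x\in\mathbb R^m$.*

*Proof.* For (i), use induction on the number of terms. We may assume $A$ and $I\setminus A$ are non-empty, so the diameter $\delta$ lies in $[h,2L]$. Pick $j\in I$ and let $H=(Fe^{-Q_j})(\cdot/\delta)$. This sum is $1$-bounded with diameter one, and $A$ is $(h/\delta)$-separated in it. Let $I_1,\dots,I_g$, $g\ge2$, be its $(1/N)$-clusters. The induction hypothesis and Proposition 2.2(ii) give
$$
M(H_A)\le\sum_aM(H_{A\cap I_a})\le C(\delta/h)^r\sum_aM(H_{I_a})\le C(\delta/h)^rM(H).
$$
By (2), $M(F_A)\le CM(H_A)$ and $M(H)\le C\delta^{-r}M(F)$. This proves (i).

For (ii), put $h=1/(1+|x|)$. Let $A$ be an $h$-cluster and $j\in A$. The sum $H=(F_Ae^{-Q_j})(\cdot/h)$ is $N$-bounded, and (2) and (i) give $M(H)\le Ch^{-2r}M(F)$. Proposition 2.2(i) at the point $hx\in B$ gives $|F_A(x)|\le Ch^{-2r}M(F)e^{Q_j(x)}$. Now add over the clusters. ∎

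The last lemma of the subsection allows the exponents outside $A$ to be unbounded. It is what removes the need for a compact parameter set.

**Lemma 2.5.** *Let $F$ be any sum and $0<h\le1$. If $A$ is $h$-separated and $\rho(Q_i)\le1$ for $i\in A$, then $M(F_A)\le Ch^{-r}\int_B|F|$.*

*Proof.* Otherwise there is a sequence, with $h$ allowed to vary, along which $M(F_A)>0$ and $\int_B|F|=o\{h^rM(F_A)\}$. Passing to a subsequence, $A$ is fixed and each $\rho(Q_i-Q_j)$ is either bounded or tends to infinity. This partitions the indices into classes $I_1,\dots,I_g$ of bounded diameter, with $A\subseteq I_1$. Corollary 2.4(i) gives $h^rM(F_A)=O\{M(F_{I_1})\}$. We may thus scale so that $M(F_{I_1})=1$ and $\int_B|F|\to0$.

Discard classes for which $F_{I_a}\equiv0$, after passing to a subsequence. Write $F_{I_a}=e^{R_a}H_a$ with $M(H_a)=1$. Here $R_1=0$ and, for $a\ge2$, $R_a$ is one of the exponents in $I_a$ plus a constant. The exponents of $H_a$ are bounded along the sequence. By Proposition 2.2(i) and Montel's theorem, we may assume $H_a\to H_a^\infty$ locally uniformly. Since $M(H_a^\infty)=1$, each limit is non-zero almost everywhere on $B$.

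For $a\ne b$, the norm of the coefficient vector of $R_a-R_b$ tends to infinity. Divided by that norm, $R_a-R_b$ converges along a subsequence to a non-zero polynomial. Hence $|R_a-R_b|\to\infty$ almost everywhere. At almost every $x\in B$, the class with the largest $R_a(x)$ therefore dominates $F(x)$, and that largest value is at least $R_1(x)=0$. Consequently
$$
\liminf|F(x)|\ge\min_a|H_a^\infty(x)|>0.
$$
By Fatou's lemma, this contradicts $\int_B|F|\to0$. ∎

### 2.3 Bounds uniform in the dimension

Two more lemmas are needed for Theorem 2.1. The first relates $\rho$ to total variation in a fixed dimension.

Consider a family of degree $s$ on $\mathbb R^m$ and let $a=\sup p_1$. The set $K_0=\{p_1\ge ae^{-3}\}$ is convex and bounded, with non-empty interior. The quantities in Theorem 2.1 are affine invariant, so by John's theorem we may choose coordinates in which $B\subseteq K_0\subseteq m\bar B$. Write $p_i=\kappa_ip_1e^{Q_i}$ with $\kappa_i>0$ and $Q_i\in\mathcal Q$, and put $\rho_0=1/(24m)$.

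**Lemma 2.6.** *In these coordinates there are $C<\infty$ and $\tau\in(0,1]$, depending on $m$ only, such that*

*(i) $p_1\ge1/C$ on $B$;*

*(ii) if $Q\in\mathcal Q$, $\rho(Q)\le2\rho_0$, and $p_1e^Q$ is log-concave, then $p_1(x)e^{Q(x)}\le Ce^{-|x|/C}$ and $\int p_1e^Q\ge1/C$;*

*(iii) $V(p_1,p_i)\le\tau$ implies $\rho(Q_i)\le\rho_0/2$;*

*(iv) $\max\{\rho(Q_i),\rho(Q_j)\}\le\rho_0$ implies $V(p_i,p_j)\le C\rho(Q_i-Q_j)$.*

*Proof.* Let $Q$ be as in (ii) and $g=p_1e^Q$. Then $|Q|\le1/2$ on $4m\bar B$. Pick $x_0\in K_0$ with $p_1(x_0)\ge a/e$. We have $g(x_0)\ge ae^{-3/2}$. The sphere $|x-x_0|=3m$ lies in $4m\bar B\setminus K_0$, so $g\le ae^{-5/2}$ on it, and $g\le ae^{1/2}$ inside it. Log-concavity along rays from $x_0$ gives
$$
g(x)\le ae^{3/2}e^{-|x-x_0|/(3m)}\quad\text{for all }x.
$$
Also $g\ge ae^{-7/2}$ on $B$. Taking $Q=0$ and integrating shows $1/C\le a\le C$, and (i) and (ii) follow.

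By (i), $\int_B|e^R-1|\le CV(p_1,p_i)$ for the polynomial $R=Q_i+\log\kappa_i$. If this integral tends to zero along a sequence of polynomials of degree at most two, the polynomials tend to zero in measure on $B$, and hence so do their coefficients. This proves (iii).

For (iv), use $|e^u-e^v|\le|u-v|(e^u+e^v)$ and (ii) to get
$$
\|p_1e^{Q_i}-p_1e^{Q_j}\|_1\le C\rho(Q_i-Q_j).
$$
Both functions have integral at least $1/C$, so normalizing them changes the bound by a constant factor only. ∎

The second lemma is a version of the localization theorem of Fradelizi and Guédon (2006). We include the short bisection proof.

**Lemma 2.7.** *Let $g_1,\dots,g_J$ be continuous functions on a convex body $K\subset\mathbb R^d$. There is a log-concave probability measure $\lambda$ on $K$, supported on an affine subspace of dimension at most $J$, such that $\int_Kg_j(x)\,\mathrm dx=\operatorname{vol}(K)\int g_j\,\mathrm d\lambda$ for every $j$.*

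*Proof.* We may assume $d>J$ and, after subtracting constants, $\int_Kg_j=0$. Enumerate the surjective affine maps $\Psi_1,\Psi_2,\dots$ from $\mathbb R^d$ to $\mathbb R^{J+1}$ with rational coefficients. Start from $K^0=K$, and suppose $K^{n-1}$ is a convex body on which every $g_j$ integrates to zero. The map
$$
u\mapsto\Big(\int_{K^{n-1}\cap\{u^{\mathsf T}\Psi_n\ge0\}}g_j\Big)_{j\le J}
$$
from the unit sphere of $\mathbb R^{J+1}$ to $\mathbb R^J$ is continuous and odd. By the Borsuk–Ulam theorem it has a zero $u$. Changing the sign of $u$ if necessary, $K^n=K^{n-1}\cap\{u^{\mathsf T}\Psi_n\ge0\}$ has non-empty interior, and every $g_j$ integrates to zero on it.

The intersection $K^\infty$ of these bodies has dimension at most $J$. Otherwise zero would be interior to $\Psi_n(K^\infty)$ for some $n$, contradicting the $n$th cut. Let $\lambda$ be a weak subsequential limit of the uniform distributions on $K^n$. It is supported on $K^\infty$, satisfies $\int g_j\,\mathrm d\lambda=0$, and is log-concave because weak limits preserve log-concavity (Borell, 1974). ∎

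*Proof of Theorem 2.1.* We first prove the theorem in a fixed dimension $m$, with constants depending on $m$.

For (i), let $h_0=\min(h,\tau/N)\ge\tau h/N$. The set $A$ is a union of at most $N$ of the $h_0$-clusters, so we may assume it is one such cluster. Relabel so that $1\in A$, and use the coordinates of Lemma 2.6. By part (iii) of that lemma, $\rho(Q_i)\le\rho_0/2$ for $i\in A$.

Let $i\in A$ and $j\notin A$. If $\rho(Q_j)>\rho_0$, then $\rho(Q_i-Q_j)\ge\rho_0/2$. If not, part (iv) gives $\rho(Q_i-Q_j)\ge h_0/C$. Hence $A$ is $(h/C)$-separated in the sum $F=\sum_ic_i\kappa_ie^{Q_i}$, for which $f=p_1F$. Corollary 2.4(ii) and Lemma 2.6(ii), followed by Lemma 2.5 and Lemma 2.6(i), give
$$
\|f_A\|_1\le CM(F_A)\sum_{i\in A}\int(1+|x|)^{2r}p_1e^{Q_i}\le CM(F_A)\le Ch^{-r}\int_B|F|\le Ch^{-r}\|f\|_1.
$$

For (ii), suppose $V(p_1,p_i)\le\tau$ for all $i$. Then $\rho(2Q_i)\le\rho_0$, and $p_1e^{2Q_i}$ is log-concave by assumption. The same results, with $A$ the full index set and $h=1$, give
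$$
\int f^2/p_1\le CM(F)^2\sum_i\int(1+|x|)^{4r}p_1e^{2Q_i}\le CM(F)^2\le C\|f\|_1^2.
$$

Now let $d$ be arbitrary. Exhaust the interior of $\{p_1>0\}$ by convex bodies $K$. Replace $p_i$ by $p_i1_K/\int_Kp_i$ and $c_i$ by $c_i\int_Kp_i$. Along the exhaustion, all the distances and integrals in the theorem converge to their original values, the integral in (ii) by monotone convergence. At the cost of halving $h$ and $\tau_N$, we may therefore assume the densities are supported on a convex body $K$ and are positive and continuous there.

Apply Lemma 2.7 to the $J\le N^2+3$ functions
$$
p_i,\qquad|p_i-p_j|\ \ (i<j),\qquad|f|,\qquad|f_A|,\qquad f^2/p_1.
$$
The measure $\lambda$ has a log-concave density $\ell$ on the affine hull of its support (Borell, 1974), whose dimension is some $m\le J$. If $m=0$, all $p_i$ coincide and the theorem is trivial. Otherwise the functions $p_i'=\operatorname{vol}(K)\,\ell\,p_i$ form a family of degree $s$ on that hull, and $p_i'^2/p_1'$ is log-concave whenever $p_i^2/p_1$ is.

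Each of the $J$ functions is positively homogeneous of degree one in $(p_1,\dots,p_N)$. Hence the new family, with the same $c$, has exactly the same pairwise distances and the same values of $\|f\|_1$, $\|f_A\|_1$, and $\int f^2/p_1$. The result in dimension $m$ applies to it. Taking the worst constants over $m\le N^2+3$ and $s\in\{1,2\}$ completes the proof. ∎

## 3 Gaussian mixtures near critical points

### 3.1 The optimal exponent

From now on, $c_k$ and $C_k$ denote positive constants depending on $k$ only. Since $W_q$ increases with $q$, the next theorem implies (1).

**Theorem 3.1.** *Let $k\ge2$ and $d\ge1$.*

*(i) All $G,G'\in\mathcal G_{k,d}$ satisfy $W_{4k-2}(G,G')^{4k-2}\le C_kV(p_G,p_{G'})$.*

*(ii) For every $\eta\in(0,1]$ there are $G,G'\in\mathcal G_{k,d}$ with $V(p_G,p_{G'})\le\eta$ and $W_1(G,G')\ge c_k\eta^{1/(4k-2)}$.*

The first of two lemmas converts bounds on separated sets into a coupling. The use of a cluster tree follows Heinrich and Kahn (2018).

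**Lemma 3.2.** *Let $G$ and $G'$ be probability measures on a set of at most $N$ densities, and let $q\geq1$. If $|G(A)-G'(A)|\le Kh^{-q}$ for every $h\in(0,1]$ and every $h$-separated $A$, then $W_q(G,G')^q\le N^{q+3}K$.*

*Proof.* Let $h_1<\dots<h_L$ be the positive distances in the set, so $L\le N^2$, and put $h_{L+1}=\infty$. At stage $l=1,\dots,L+1$, match as much of the remaining mass of $G$ and $G'$ as possible within each $h_l$-cluster. The first stage has no cost, and the last completes the coupling.

The partitions are nested. Hence the mass unmatched after stage $l\le L$ is $\sum_A\{G(A)-G'(A)\}_+\le NKh_l^{-q}$, where the sum is over $h_l$-clusters. Mass matched at stage $l+1$ moves a distance of at most $Nh_l$. Each stage thus costs at most $N^{q+1}K$. ∎

The second lemma constructs the extreme cancellation. For $k=2$, such a configuration appears in Hardt and Price (2015).

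**Lemma 3.3.** *For $k\ge2$ there are real numbers $b_i,\mu_i,t_i$, $i=1,\dots,2k$, such that $k$ of the $b_i$ are positive, $k$ are negative, $\mu_{2k}\ne\mu_i$ for $i<2k$, and*
$$
F(y)=\sum_ib_i\exp(\mu_iy+t_iy^2/2)=O(y^{4k-2}),\qquad y\to0.
$$

*Proof.* Let $\theta$ collect the parameters of such a sum with $N$ terms, and put $\Phi_j(\theta)=F^{(j)}(0)$. Call $\theta$ good if the $b_i$ are non-zero, the pairs $(\mu_i,t_i)$ are distinct, and $(\Phi_0,\dots,\Phi_{2N-3})$ vanishes at $\theta$ with a Jacobian of full row rank. The sum $1-e^{y^2/2}$ is good for $N=2$. We show that a term of either sign can be added to a good sum while preserving the existing signs.

Let $\theta_0$ be good and $l=2N-2$. The sum is not identically zero, so Proposition 2.2(i), with $m=1$ and $s=2$, gives $\Phi_l(\theta_0)\ne0$. For $u>0$, add the term
$$
\beta u^l\exp\{ay/u-y^2/(2u^2)\}.
$$
Its $j$th derivative at zero is $\beta u^{l-j}\mathrm{He}_j(a)$, where $\mathrm{He}_j$ is the probabilists' Hermite polynomial. The new sum is $O(y^{l+2})$ exactly when
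$$
\begin{aligned}
\Phi_j(\theta)+\beta u^{l-j}\mathrm{He}_j(a)&=0,\qquad j=0,\dots,l,\\
u\,\Phi_{l+1}(\theta)+\beta\,\mathrm{He}_{l+1}(a)&=0.
\end{aligned}
$$
At $u=0$, these equations are solved by $\theta_0$, any zero $a_0$ of $\mathrm{He}_{l+1}$, and $\beta_0=-\Phi_l(\theta_0)/\mathrm{He}_l(a_0)$. Here $\mathrm{He}_l(a_0)\ne0$, since $\mathrm{He}_{l+1}'=(l+1)\mathrm{He}_l$ and the zeros are simple.

At this solution the Jacobian in $(\theta,\beta,a)$ is block triangular. The first $l$ equations have rank $l$ in $\theta$ and do not involve $(\beta,a)$. The last two have determinant $(l+1)\beta_0\mathrm{He}_l(a_0)^2\ne0$ in $(\beta,a)$. By the implicit function theorem, for small $u>0$ there is a solution of full rank that tends to $(\theta_0,\beta_0,a_0)$ as $u\to0$. It gives a good sum with $N+1$ terms.

The polynomial $\mathrm{He}_l$ has opposite signs at the two largest zeros of $\mathrm{He}_{l+1}$, so $\beta_0$ can be given either sign. Add $k-1$ terms of each sign. At the last step $l=4k-4\ge4$, so both of these zeros are positive. The new location $a/u$ then differs from all the others for small $u$. ∎

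*Proof of Theorem 3.1.* For (i), write $p_G-p_{G'}=\sum_ic_ip_i$ over the at most $2k$ distinct components. Apply Theorem 2.1(i) with $N=2k$ and $s=2$. Every $h$-separated $A$ satisfies
$$
|G(A)-G'(A)|=\Big|\int f_A\Big|\le C_kh^{-(4k-2)}V(p_G,p_{G'}),
$$
and Lemma 3.2 gives the claim.

For (ii) it suffices to take $d=1$, since appending independent standard normal coordinates changes no distance. Take the numbers from Lemma 3.3. They satisfy $\sum_ib_i=0$, and we scale them so that the positive $b_i$ add to one. For small $\delta>0$, let $G$ and $G'$ be the positive and negative parts of the signed measure with mass $b_i$ at $p_i=\mathcal N(\delta\mu_i,1+\delta^2t_i)$.

The difference $p_G-p_{G'}$ has Fourier transform $F(\mathrm i\delta\xi)e^{-\xi^2/2}$, so its derivatives in $\delta$ of order less than $4k-2$ vanish at $\delta=0$. Its derivative of order $4k-2$ is bounded in $L^1$ for small $\delta$. Taylor's theorem gives $V(p_G,p_{G'})\le C_k\delta^{4k-2}$.

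Comparing the probabilities of $(-\infty,\delta\mu_{2k}]$ shows that $V(p_{2k},p_i)\ge c_k\delta$ for $i<2k$. Every coupling matches mass $|b_{2k}|$ at $p_{2k}$ with other components, so $W_1(G,G')\ge c_k\delta$. Take $\delta$ to be a small multiple of $\eta^{1/(4k-2)}$. ∎

The exponent improves when some components are separated, and the constants remain free of the dimension.

**Corollary 3.4.** *Let $G,G'\in\mathcal G_{k,d}$. Suppose $G$ has $k_0$ components with weights at least $\omega$ and pairwise distances at least $\Delta\in(0,1]$. Put $K=\Delta^{-(4k-2)}V(p_G,p_{G'})$ and $q=4(k-k_0)+2$. If $K\le c_k\omega$, then $W_q(G,G')^q\le C_kK$. If also $k_0=k$, the weights $w_i,w_i'$ and components $p_i,p_i'$ can be labeled so that*
$$
|w_i-w_i'|+w_iV(p_i,p_i')\le C_kK,\qquad i=1,\dots,k.
$$

*Proof.* Consider the $\{\Delta/(2k)\}$-clusters $A$ of all components of $G$ and $G'$. The $k_0$ given components lie in different clusters, and Theorem 2.1(i) gives $\|f_A\|_1\le C_kK$ for every cluster. For small enough $c_k$, each of those $k_0$ clusters therefore contains a component of $G'$. It follows that no cluster has more than $2(k-k_0+1)$ members.

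Let $A'$ be $h$-separated. Theorem 2.1(i) applied within each cluster gives $\|f_{A'}\|_1\le\sum_A\|f_{A'\cap A}\|_1\le C_kh^{-q}K$. Lemma 3.2 now proves the first claim.

If $k_0=k$, each cluster contains one component of each mixture, so $\|w_ip_i-w_i'p_i'\|_1\le C_kK$. Integration bounds $|w_i-w_i'|$, and the triangle inequality then bounds $w_i\|p_i-p_i'\|_1$. ∎

### 3.2 Estimation and confidence regions under contamination

We use the following result of Ashtiani et al. (2020). There is an absolute constant $C_0$ and, for $\epsilon,\alpha\in(0,1)$, a sample size
$$
n_0=kd^2\epsilon^{-2}\operatorname{polylog}\{kd/(\epsilon\alpha)\}
$$
with this property. From $n\ge n_0$ independent observations with any density $p$, one can construct a density $\hat p$ such that, with probability at least $1-\alpha$,
$$
V(\hat p,p)\le C_0\inf_{G\in\mathcal G_{k,d}}V(p_G,p)+\epsilon.\tag{4}
$$
Given $\eta\in[0,1)$, define the region
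$$
\mathcal R=\{G\in\mathcal G_{k,d}:V(p_G,\hat p)\le(C_0+1)\eta+\epsilon\}.
$$
Let $\hat G$ minimize $V(p_G,\hat p)$ to within $\epsilon$ over $\mathcal G_{k,d}$. Searching a countable dense subset makes this choice measurable, and $\hat G$ does not depend on $\eta$.

**Theorem 3.5.** *Let $k\ge2$, and suppose the $n$ observations are independent with a density $p$ satisfying $V(p,p_G)\le\eta$ for some $G\in\mathcal G_{k,d}$.*

*(i) If $n\ge n_0$, then with probability at least $1-\alpha$,*
$$
G\in\mathcal R\quad\text{and}\quad W_{4k-2}(\hat G,G)\le C_k(\eta+\epsilon)^{1/(4k-2)}.
$$
*The $W_{4k-2}$-diameter of $\mathcal R$ is always at most $C_k(\eta+\epsilon)^{1/(4k-2)}$.*

*(ii) For every $\eta\in(0,1)$, every $n$, and every estimator $\tilde G$, there are $G\in\mathcal G_{k,d}$ and a density $g$ such that, under $p=(1-\eta)p_G+\eta g$, the error $W_1(\tilde G,G)$ is at least $c_k\eta^{1/(4k-2)}$ with probability at least $1/2$.*

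*Proof.* On the event (4), $V(\hat p,p_G)\le(C_0+1)\eta+\epsilon$. Hence $G\in\mathcal R$ and $V(p_{\hat G},p_G)\le2(C_0+1)\eta+3\epsilon$. Any two members of $\mathcal R$ satisfy the same bound. Theorem 3.1(i) now gives (i).

Part (ii) uses the two-point argument of Chen et al. (2018). Take $G$ and $G'$ from Theorem 3.1(ii), let $v=V(p_G,p_{G'})\le\eta$, and define a density $g$ by
$$
\eta g=(1-\eta)(p_{G'}-p_G)_++\{\eta-(1-\eta)v\}\mathcal N(0,I_d).
$$
Define $g'$ by exchanging $G$ and $G'$. Then $(1-\eta)p_G+\eta g=(1-\eta)p_{G'}+\eta g'$, so the data have the same distribution in both cases. By the triangle inequality, $\tilde G$ is at distance at least $W_1(G,G')/2$ from one of $G$ and $G'$. For at least one of them, this happens with probability at least $1/2$. ∎

Taking $\epsilon=\eta$ shows that the minimax error has exact order $\eta^{1/(4k-2)}$ once $n$ exceeds $d^2/\eta^2$ by logarithmic factors. The same estimator attains the improved bounds of Corollary 3.4 without knowing $k_0$, $\Delta$, or $\omega$. In particular, its error is linear in $\eta+\epsilon$ when all components are separated and have weights bounded below.

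### 3.3 A formula for the total variation distance

Devroye et al. (2018) determined the total variation distance between two Gaussians up to absolute constants. Davies et al. (2022) gave lower bounds for two-component mixtures with a shared covariance matrix. Under boundedness conditions, distances between mixtures have also been compared with finitely many moments (Liu and Moitra, 2022; Doss et al., 2023). Theorem 2.1 gives a formula that needs no such conditions.

Let $p_i=\mathcal N(\mu_i,\Sigma_i)$, $i=1,\dots,N$, and $c\in\mathbb R^N$. The Hellinger distance $H(p,p')=\{1-\int(pp')^{1/2}\}^{1/2}$ is explicit for Gaussians and satisfies $H^2\le V\le\sqrt2H$. For $h>0$, form the $h$-clusters $A$ with respect to $H$, and pick a member $p_A=\mathcal N(\mu_A,\Sigma_A)$ of each. Define
$$
D=\sum_AD_A,\qquad D_A^2=\int\frac{f_A^2}{p_A}=\sum_{i,j\in A}c_ic_j\int\frac{p_ip_j}{p_A}.
$$
Put $\Lambda=\Sigma_i^{-1}+\Sigma_j^{-1}-\Sigma_A^{-1}$ and $b=\Sigma_i^{-1}\mu_i+\Sigma_j^{-1}\mu_j-\Sigma_A^{-1}\mu_A$. When $\Lambda$ is positive definite, the last integral equals
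$$
\Big(\frac{\det\Sigma_A}{\det\Sigma_i\det\Sigma_j\det\Lambda}\Big)^{1/2}
\exp\Big\{\frac{b^{\mathsf T}\Lambda^{-1}b-\mu_i^{\mathsf T}\Sigma_i^{-1}\mu_i-\mu_j^{\mathsf T}\Sigma_j^{-1}\mu_j+\mu_A^{\mathsf T}\Sigma_A^{-1}\mu_A}{2}\Big\}.
$$

**Theorem 3.6.** *There are $h_N>0$ and $C_N<\infty$, depending on $N$ only, such that with $h=h_N$ every $\Lambda$ above is positive definite and*
$$
D/C_N\le\Big\|\sum_ic_ip_i\Big\|_1\le D.
$$

*Proof.* The upper bound follows from the triangle and Cauchy–Schwarz inequalities.

With respect to $V$, each cluster is $h^2$-separated and has diameter at most $\sqrt2Nh$. Two univariate normal distributions with variance ratio at least $3/2$ are at a distance bounded below by an absolute constant. Considering projections therefore shows that, for small $h$, $\Sigma_i\preceq(3/2)\Sigma_A$ for all $i\in A$. Thus $\Lambda$ is positive definite and $p_i^2/p_A$ is log-concave. If also $\sqrt2Nh\le\tau_N$, parts (ii) and (i) of Theorem 2.1 give
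$$
D_A\le C_N\|f_A\|_1\le C_N^2h^{-2r}\|f\|_1.
$$
Adding over the clusters completes the proof. ∎

The formula also yields an accurate numerical method. Omit the clusters with $D_A=0$, and draw $X$ from the density $g=\sum_AD_Ap_A/D$. Then $|f(X)|/g(X)$ is unbiased for $\|f\|_1$. By the Cauchy–Schwarz inequality, its second moment is at most $D^2\le C_N^2\|f\|_1^2$. In exact arithmetic, an average of $C_k\epsilon^{-2}$ draws therefore estimates the distance between two $k$-component mixtures with relative error $\epsilon$, with probability at least $3/4$. The number of draws depends neither on the dimension nor on how small the distance is.

## 4 Final remarks

Standardizing before passing to the limit separates two features of a mixture near a critical point. The shape of a linear combination of components stays in a compact class with non-zero limits, and only its size degenerates. The sign changes of the limits determine how fast it can do so. Localization shows that neither feature depends on the dimension.

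The proof of Theorem 3.1(i) applies unchanged to mixtures from any family of degree $s$, with $s(2k-1)$ in place of $4k-2$. It thus covers Gaussian mixtures whose components are truncated to a common convex set. It also covers mixtures from any natural exponential family with log-concave carrier, with exponent $2k-1$ and an unrestricted natural parameter.

Several questions remain. First, our constants, including the threshold $h_N$, come from compactness arguments and are not explicit. Second, we do not claim that the estimator in Theorem 3.5 can be computed in polynomial time, or that $n_0$ is the smallest sample size at which the optimal error is attained. Third, our count of sign changes is specific to $s\le2$, and the optimal exponent for polynomials of higher degree is unknown to us.
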